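\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=2.2cm]{geometry}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Minimizers asymptotic to the model cones]{Perimeter minimizers asymptotic to the model cones in the Heisenberg group}
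\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the global perimeter minimizers of the Heisenberg groups $\hn$, $n\geq2$, which are asymptotic to the horizontal hyperplane or to the hyperbolic paraboloid. No regularity or graphicality is assumed. In the first case they are parametrized, up to left translations, by the holomorphic quadratic forms on $\mathbb C^n$. This yields new minimizers and a Bernstein theorem with a sharp growth exponent. In the second case the only minimizer other than the paraboloid is, up to isometries and dilations, the recent counterexample to the sub-Riemannian Bernstein conjecture.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with global minimizers of the horizontal perimeter in the Heisenberg groups $\hn$, $n\geq 2$. It is now known that they need not be flat, even when they are smooth and non-characteristic, so that the Bernstein problem has become a classification problem. We solve it under one assumption at infinity: the blow-down is one of the two basic non-vertical minimal cones, the horizontal hyperplane or the hyperbolic paraboloid. In both cases we find all the minimizers. We first describe the Euclidean model for results of this kind.

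\subsection*{The Euclidean picture}
A perimeter minimizer in Euclidean space whose blow-down is a half-space is itself a half-space. In high dimension there are other blow-downs, and one asks for all the minimizers asymptotic to a given cone. For minimizing quadratic cones, Simon and Solomon (cf. \cite{SS}, and \cite{ES} for a local version) proved that the answer consists of the translates of the cone and of the leaves of the Hardt--Simon foliation (cf. \cite{HS}). For more general cones, Chan (cf. \cite{Chan}) attached complete minimal hypersurfaces to slowly growing Jacobi fields. These results rest on the monotonicity formula, on De Giorgi's regularity theorem and on the ellipticity of the Jacobi operator.

\subsection*{The sub-Riemannian Bernstein problem}
Denote the points of $\hn$ by $(z,t)$, where $z=x+iy\in\mathbb C^n$. In $\hh^1$, a complete, connected, oriented, stable $C^2$-surface is congruent to a vertical plane, to the horizontal plane $t=0$ or to the paraboloid $t=xy$ (cf. \cite{HRR}, and \cite{BSV,CHMY,DGNP,RR} for related results). It was conjectured that, in low dimension, vertical hyperplanes are the only complete, stable, non-characteristic hypersurfaces of $\hn$. Giovannardi, Pinamonti and Verzellesi (cf. \cite{GPV}) proved this in $\hh^2$ under three structural assumptions and a volume growth condition. Giovannardi and Verzellesi (cf. \cite{GV}) then disproved it for every $n\geq2$. Precisely, \cite[Theorem 1.2]{GV} provides a function $\phi\in C^\infty(\rr^n)$, odd in $x_1$, such that
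\begin{equation}\label{reduced}
\divv\left(\frac{\nabla\phi}{\sqrt{|\nabla\phi|^2+4|x|^2}}\right)=0
\end{equation}
and $\partial_1\phi\geq1$. The hypersurface $t=\langle x,y\rangle+\phi(x)$ is then a smooth, non-characteristic, entire intrinsic graph which bounds a global perimeter minimizer. It is natural to ask how many such objects exist, and whether the special form of this one is essential. To our knowledge, no class of non-flat minimizers has been classified when $n\geq2$.

We say that a set $E$ is \emph{asymptotic} to a cone $C$ if its intrinsic dilations $\delta_{1/R}E$ converge to $C$ in $L^1_{loc}$ as $R\to\infty$.

\subsection*{The horizontal hyperplane}
Let $\gamma\in(1,2)$ be the positive root of $\gamma(\gamma+2n-3)=4n-4$, that is
\[
\gamma=\frac{\sqrt{(2n+1)^2-8}-(2n-3)}{2}.
\]
In $\hh^2$, $\gamma=(\sqrt{17}-1)/2$.

\begin{theorem}[Minimizers asymptotic to the hyperplane]\label{plane}
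Let $n\geq2$. For every homogeneous holomorphic quadratic polynomial $f$ on $\mathbb C^n$ there is a continuous function $u_f:\mathbb C^n\to\rr$, with $u_0=0$, whose subgraph is a global perimeter minimizer and which satisfies
\[
u_f(z)=|z|^{\gamma-2}\re f(z)+O\left(|z|^{2\gamma-2}\right)\qquad\text{as }|z|\to\infty.
\]
A global perimeter minimizer is asymptotic to $\{t<0\}$ if and only if it is a left translate of the subgraph of some $u_f$. The polynomial and the translation are unique.
\end{theorem}

Thus, in contrast with the Euclidean case, a hyperplane carries a family of non-flat minimizers, of real dimension $n(n+1)$ modulo translations. Theorem \ref{plane} lists in particular all the entire area-minimizing $t$-graphs of subquadratic growth, and it has the following immediate consequence.

\begin{corollary}[Sharp Bernstein theorem]\label{bern}
Let $n\geq2$, and assume that $\{t<u(z)\}$ is a global perimeter minimizer. If $u=o(|z|^\gamma)$ as $|z|\to\infty$, then $u$ is affine. The conclusion fails under the assumption $u=O(|z|^\gamma)$.
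\end{corollary}

\subsection*{The hyperbolic paraboloid}
Let $\sigma\in(1,2)$ be the positive root of $\sigma(\sigma+n-3)=n-1$. In $\hh^2$, $\sigma$ is the golden ratio.

\begin{theorem}[Minimizers asymptotic to the paraboloid]\label{parab}
Let $n\geq2$ and set $\phi_0=0$. For every $a\in\rr^n\setminus\{0\}$ there is a smooth entire solution $\phi_a$ to \eqref{reduced} such that
\[
\phi_a(x)=|x|^{\sigma-1}\langle a,x\rangle+o(|x|)\qquad\text{as }|x|\to\infty.
\]
A global perimeter minimizer is asymptotic to $\{t<\langle x,y\rangle\}$ if and only if it is a left translate of $\{t<\langle x,y\rangle+\phi_a(x)\}$ for some $a\in\rr^n$. When $a\neq0$, this set is obtained from the counterexample of \cite{GV} by a rotation and a dilation.
\end{theorem}

Hence the counterexample of \cite{GV} is determined by its blow-down. Its smoothness, its graphicality and its $n$-dimensional group of translational symmetries are all forced by the behavior at infinity.

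\subsection*{The strategy}
We use neither a monotonicity formula nor a regularity theorem for minimizers. The main tool is Proposition \ref{compact}: if minimizers lie within height $\eps\to0$ of smooth approximate solutions, then their rescaled heights converge uniformly to a solution of the linearized equation. The latter is only hypoelliptic, and its degenerate direction moves with the solution. We therefore work with the sets themselves, combining De Giorgi's iteration with H\"ormander's estimate \cite{Hor}. This is where $n\geq2$ is needed.

We then run an excess decay argument at infinity modulo a finite dimensional family, in the spirit of Allard and Almgren \cite{AA}. Each cone presents its own difficulty. The horizontal hyperplane of $\hh^2$ is resonant, since holomorphic cubics produce dilation-invariant Jacobi fields. We rule them out by computing a third order obstruction, following the treatment of neutral modes in \cite{MZ}. The paraboloid has a characteristic set which runs to infinity, and there we use rotated exact solutions as barriers.

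We stress that the blow-down is assumed, so that we do not classify all the minimizers of $\hn$. In particular we do not treat the cones $t=x_1y_1+\dots+x_ky_k$ with $0<k<n$, nor the Bernstein problem for intrinsic Lipschitz graphs. Also, we do not study the regularity of $u_f$ beyond continuity.

\subsection*{Plan of the paper}
Section \ref{secprel} contains the preliminaries and a comparison principle. In Section \ref{seclin} we prove the linearization result, and in Section \ref{secexp} we set up the analysis at infinity. Theorem \ref{plane} is proved in Section \ref{secplane}, and Theorem \ref{parab} in Section \ref{secparab}.

\section{Preliminaries}\label{secprel}

\subsection{The Heisenberg group}
Throughout, $n\geq2$. We identify $\mathbb C^n$ with $\rr^{2n}$, and we let $J(x,y)=(-y,x)$. The group law and the dilations of $\hn$ are
\[
(z,t)\cdot(z',t')=(z+z',\,t+t'-\langle Jz,z'\rangle),\qquad \delta_\lambda(z,t)=(\lambda z,\lambda^2t).
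\]
The horizontal gradient is $\nabla_z-Jz\,\partial_t$. For $R>0$, a set $E\subseteq\hn$ and a function $u$ on $\rr^{2n}$, we write
\[
E^R=\delta_{1/R}E,\qquad u^R(z)=R^{-2}u(Rz).
\]
We denote by $B_R$ the Euclidean ball centered at the origin, and we set $D=\{1/2\leq|z|\leq2\}\subseteq\rr^{2n}$.

\subsection{Perimeter minimizers}
The horizontal perimeter $\per(E,\cdot)$ is the total variation of the horizontal gradient of the indicator function of $E$. A set of locally finite perimeter is a \emph{global perimeter minimizer}, or simply a \emph{minimizer}, if no compactly supported modification decreases its perimeter. We use the following standard facts (cf. \cite{LR,MV}). Minimizers satisfy uniform volume density estimates, so that we can take $E$ open, with $\partial E$ equal to the support of its perimeter. An $L^1_{loc}$-limit of minimizers is a minimizer, and the indicator functions converge locally uniformly away from its boundary.

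If $K\subseteq\rr^{2n}$ is compact and $v\in C(K)$, we set
\[
d_K(E,v)=\inf\big\{\lambda>0\,:\,\{t<v-\lambda\}\subseteq E\subseteq\{t<v+\lambda\}\text{ in }K\times\rr\big\}.
\]
Together with the supremum norm $\|\cdot\|_K$, it satisfies the obvious triangle inequalities. Let $Q$ be a quadratic form, and let $E$ be a minimizer asymptotic to $\{t<Q\}$. Applying the above uniform convergence at all scales larger than $R$, we get
\begin{equation}\label{trap}
d_K(E^R,Q)\to0\quad\text{as }R\to\infty,\qquad\text{for every compact }K.
\end{equation}

\subsection{$t$-graphs}
If $u$ is Lipschitz, the perimeter of $\{t<u\}$ in $\Om\times\rr$ is $\int_\Om|W_u|$, where $W_u=\nabla u+Jz$. Where $u$ is smooth and $W_u\neq0$, we let
\[
\M u=\divv\frac{W_u}{|W_u|}.
\]
Left translations act on graphs by adding constants and by
\[
\tau_hu(z)=u(z+h)+\langle Jh,z\rangle,\qquad W_{\tau_hu}(z)=W_u(z+h).
\]
Unitary maps of $\mathbb C^n$ are symmetries as well. If $\M Q=0$ and $\Pi$ is the orthogonal projection onto $W_Q^\perp$, the linearization of $\M$ at $Q$ is
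\[
\Lin w=\divv\frac{\Pi\nabla w}{|W_Q|}.
\]
We call its solutions \emph{Jacobi fields}. The $1$-form dual to $W_Q$ has differential $2\sum dx_i\wedge dy_i$. As $n\geq2$, the distribution $W_Q^\perp$ is therefore bracket-generating of step two, and $\Lin$ is hypoelliptic where $W_Q\neq0$ (cf. \cite{Hor}).

A Lipschitz function $u$ is a \emph{subsolution} if $\int(|W_{u-\varphi}|-|W_u|)\geq0$ for every compactly supported Lipschitz $\varphi\geq0$. It is a \emph{supersolution} if the same holds for $\varphi\leq0$, and a \emph{solution} if it is both. By convexity, a smooth $u$ with $W_u\neq0$ and $\M u\geq0$ is a subsolution, and symmetrically for supersolutions. Every smooth datum on the boundary of a ball is attained by a Lipschitz solution (cf. \cite{CHY,PSTV}), and subgraphs of solutions minimize the perimeter (cf. \cite{SV}).

\subsection{Comparison}
The first part of the next lemma is due to Cheng, Hwang and Yang (cf. \cite{CHY}).

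\begin{lemma}\label{comp}
Let $\Om\subseteq\rr^{2n}$ be open and bounded.
\begin{enumerate}
\item[(i)] Let $u,v$ be Lipschitz on $\overline\Om$, respectively a subsolution and a supersolution in $\Om$. If $u\leq v$ on $\partial\Om$, then $u\leq v$ in $\Om$.
\item[(ii)] Let $E$ be a minimizer with $d_K(E,0)<\infty$ for every compact $K$, and let $v$ be a Lipschitz supersolution near $\overline\Om$. If $E\subseteq\{t\leq v\}$ over a neighborhood of $\partial\Om$, then the same holds over $\Om$. The symmetric statement holds for subsolutions.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\varphi=(u-v-\delta)_+$, with $\delta>0$. Comparing $u$ with $u-\varphi/2$ and $v$ with $v+\varphi/2$, we get
\[
\int_{\{\varphi>0\}}\big(|W_u|+|W_v|\big)\leq\int_{\{\varphi>0\}}|W_u+W_v|.
\]
Hence $W_u$ and $W_v$ are parallel a.e. on $\{\varphi>0\}$, so that $\langle\nabla\varphi,JW_v\rangle=0$ a.e. Since $\divv JW_v=-2n$, we obtain $\int\varphi=0$.

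(ii) For small $\lambda>0$, set
\[
u_\lambda(z)=\sup\left\{t+\langle Jh,z\rangle-|h|^2/\lambda\,:\,(z+h,t)\in E,\ |h|<1\right\}.
\]
Near $\overline\Om$ only the vectors with $|h|\leq C\sqrt\lambda$ matter. Thus $u_\lambda$ is Lipschitz there, and $u_\lambda\leq v+o(1)$ on $\partial\Om$ as $\lambda\to0$. Its subgraph $G$ contains $E$, and is a countable union of left translates $E_1,E_2,\dots$ of $E$. Let $F\subseteq G$ with $G\setminus F\Subset A$, where $A$ is open and bounded. Since $E_1$ is a minimizer,
\[
\per(F\cup E_1,A)\leq\per(F,A)+\per(E_1,A)-\per(F\cap E_1,A)\leq\per(F,A).
\]
Iterating and using lower semicontinuity, $\per(G,A)\leq\per(F,A)$. Therefore $u_\lambda$ is a subsolution, and we conclude by (i).
\end{proof}

\section{Linearization of minimizers}\label{seclin}

\begin{proposition}\label{compact}
Let $Q$ be smooth in an open set $\Om\subseteq\rr^{2n}$, with $W_Q\neq0$ and $\M Q=0$. Let $E_j$ be minimizers, let $\eps_j\to0^+$, and let $v_j\to Q$ in $C^\infty_{loc}(\Om)$. Assume that, for every compact $K\subseteq\Om$,
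\[
\|\M v_j\|_K=o(\eps_j),\qquad d_K(E_j,v_j)=O(\eps_j).
\]
Then, up to a subsequence, there is a smooth Jacobi field $w$ in $\Om$ such that $d_K(E_j,v_j+\eps_jw)=o(\eps_j)$ for every compact $K\subseteq\Om$.
\end{proposition}
\begin{proof}
The statement is local. We use the coordinates $(z,s)$ given by $t=v_j(z)+\eps_js$, and we let $\chi_j(z,s)$ be the indicator function of $E_j$. We may assume that $\chi_j=1$ for $s\leq-M$ and $\chi_j=0$ for $s\geq M$. Set $W_j=W_{v_j}$ and $\nu_j=W_j/|W_j|$, and let $\Pi_j$ be the projection onto $\nu_j^\perp$. The horizontal gradient of the indicator function is the measure
\[
m_j=\eps_j\nabla_z\chi_j-W_j\,\partial_s\chi_j,
\]
and $|m_j|$ is the perimeter. Define the \emph{excess} $\Ex_j=|m_j|-\langle m_j,\nu_j\rangle$. Writing $m_j=\vartheta_j|m_j|$, we have
\begin{equation}\label{exlow}
\Ex_j\geq\tfrac12|\Pi_j\vartheta_j|^2\,|m_j|,\qquad \Pi_jm_j=\eps_j\Pi_j\nabla_z\chi_j.
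\end{equation}

Let $B\Subset\Om$ be a ball, and let $\psi$ be smooth, with $\psi\geq M$ near $\partial B$. Set $A_\psi=\{z\in B,\ s>\psi(z)\}$, and compare $E_j$ with $E_j\setminus A_\psi$. For almost every vertical translate of $\psi$, minimality gives
\begin{equation}\label{cut1}
|m_j|(A_\psi)\leq\int_B\chi_j(z,\psi)\,|W_j+\eps_j\nabla\psi|\,dz.
\end{equation}
Subtracting the divergence theorem for $\nu_j$ on $E_j\cap A_\psi$, we get
\begin{equation}\label{cut2}
\Ex_j(A_\psi)\leq\int_B\chi_j(z,\psi)\Big(|W_j+\eps_j\nabla\psi|-\langle W_j+\eps_j\nabla\psi,\nu_j\rangle\Big)dz+\eps_j\|\M v_j\|_{\overline B}\int_{A_\psi}\chi_j.
\end{equation}
The term in parentheses is at most $4\eps_j^2|\nabla\psi|^2/|W_j|$. Divided by $\eps_j^2$, it converges to $|\Pi\nabla\psi|^2/(2|W_Q|)$.

\textbf{Step 1: compactness.} Consider the vector fields
\[
X_{j,i}=\langle\Pi_je_i,\nabla_z\rangle\quad(1\leq i\leq2n),\qquad X_{j,0}=\eps_j\langle\nu_j,\nabla_z\rangle-|W_j|\partial_s,
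\]
and denote their collection by $X_j$. Notice that $X_{j,0}\chi_j=\langle m_j,\nu_j\rangle$. Let $B'\subseteq B$ be concentric balls whose radii differ by at least $\rho\in(0,1)$. Let $k\geq-M-2$ and $U=B'\times(k+\rho,\infty)$. Choose $\psi\geq k$ as above, with $\psi=k$ on $B'$ and $|\nabla\psi|\leq C/\rho$. We apply \eqref{cut1} and \eqref{cut2} to $\psi+c$, and we average over $c\in(0,\rho)$. By \eqref{exlow} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cacc}
|X_j\chi_j|(U)\leq C\left(|m_j|(U)+\eps_j^{-2}\Ex_j(U)\right)\leq C\rho^{-3}\int_{B\times(k,\infty)}\chi_j.
\end{equation}

The fields $X_j$ converge smoothly to a system which, together with its first commutators, spans $\rr^{2n+1}$. Hence, for $g$ supported in a fixed compact set,
\begin{equation}\label{sob}
\|g\|_{W^{1/4,1}}\leq C\big(|X_jg|(\rr^{2n+1})+\|g\|_{L^1}\big),
\end{equation}
with $C$ independent of $j$ (cf. \cite[Section 4]{Hor}). Indeed, compose locally the flows of $2n$ independent fields, for times $h_1,\dots,h_{2n}$, with a commutator of two flows for time $|h_0|^{1/2}$, taken in the reverse order if $h_0<0$. This gives maps $\Phi_h$ such that $h\mapsto\Phi_h(p)$ is a $C^1$ chart around $p$, uniformly in $j$ and $p$. Moreover $\|g\circ\Phi_h-g\|_{L^1}\leq C|h|^{1/2}|X_jg|(\rr^{2n+1})$, and \eqref{sob} follows by integration in $h$.

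By \eqref{cacc} and \eqref{sob}, a subsequence of $\chi_j$ converges in $L^1_{loc}$ to an indicator function $\chi$. Since $\Ex_j\to0$, the measures $|m_j|$ converge weakly to $-|W_Q|\partial_s\chi$. Thus $\chi$ is non-increasing in $s$, that is, $\chi$ is the indicator function of $\{s<w(z)\}$ for a bounded function $w$.

\textbf{Step 2: the equation.} Let $U$ be open and $Y\in C^\infty_c(U;\rr^{2n})$. By \eqref{exlow},
\[
\eps_j^{-2}\Ex_j(U)\geq-\int\chi_j\divv_z(\Pi_jY)-\frac12\int|Y|^2\,d|m_j|.
\]
We pass to the limit. Taking first $Y$ independent of $s$ for $|s|\leq M$, we see that $\Pi\nabla w\in L^2_{loc}$. By Friedrichs' lemma there are uniformly bounded smooth functions $w_l$, with $w_l\to w$ a.e. and $\Pi\nabla w_l\to\Pi\nabla w$ in $L^2_{loc}$. Hence, for general $Y$, the right-hand side converges to
\[
\int\Big(\langle Y(z,w),\Pi\nabla w\rangle-\tfrac12|Y(z,w)|^2|W_Q|\Big)dz.
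\]
We optimize over $Y$, with $U=A_\psi$, and we use \eqref{cut2}. For almost every vertical translate of $\psi$,
\begin{equation}\label{limmin}
\int_{B\cap\{w>\psi\}}\frac{|\Pi\nabla w|^2}{|W_Q|}\leq\int_{B\cap\{w>\psi\}}\frac{|\Pi\nabla\psi|^2}{|W_Q|}.
\end{equation}
Let $0\leq\varphi\in C_c^\infty(B)$, and let $\zeta\geq0$ be smooth, null on $\supp\varphi$ and large near $\partial B$. We choose $\psi=w_l-\varphi+\zeta+\delta$, for a generic $\delta>0$. As $l\to\infty$, the set $\{w>\psi\}$ converges in measure to $\{\varphi>\delta\}$. Letting also $\delta\to0$, we find
\[
\int_B\frac{|\Pi\nabla w|^2}{|W_Q|}\leq\int_B\frac{|\Pi\nabla(w-\varphi)|^2}{|W_Q|}.
\]
Hence $\Lin w\geq0$ weakly. The same argument from below gives $\Lin w\leq0$. By hypoellipticity, $w$ is smooth.

\textbf{Step 3: uniform convergence.} The functions $v_j+\eps_jw$ satisfy the same assumptions as $v_j$, so that we may suppose $w=0$. Fix $\delta>0$ and a ball of radius $2r$ compactly contained in $\Om$. Let $V_{j,l}$ be the integral of $\chi_j$ over the product of the concentric ball of radius $r(1+2^{-l})$ and of the half-line $(\delta(1-2^{-l}),\infty)$. We apply \eqref{sob} to $\chi_j$ times a cut-off function. By \eqref{cacc} and the Sobolev embedding,
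\[
V_{j,l+1}^{1/p}\leq C\,8^lV_{j,l},
\]
where $p>1$ and $C$ are independent of $j$ and $l$. Since $V_{j,0}\to0$, De Giorgi's iteration gives $\lim_lV_{j,l}=0$ for large $j$. Hence $E_j\subseteq\{t\leq v_j+\delta\eps_j\}$ over the ball of radius $r$. The lower bound is symmetric.
\end{proof}

\section{Expansions at infinity}\label{secexp}

Let $Q$ be a quadratic form. Let $\J$ be a finite dimensional normed space of continuous functions on $\rr^{2n}\setminus\{0\}$, spanned by homogeneous functions. A \emph{family modelled on $\J$} is a map $\J\ni P\mapsto v_P$, with $v_0=Q$, such that for every compact $K\subseteq\rr^{2n}\setminus\{0\}$ the function $v_P$ is continuous on $K$ for small $P$, and
\begin{equation}\label{fam}
\|v_P-v_{P'}-(P-P')\|_K=o(|P-P'|)\qquad\text{as }P,P'\to0.
\end{equation}
The family is \emph{equivariant} if $(v_P)^R=v_{P^R}$ for every $R>0$. Given $E$ as in \eqref{trap}, we set
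\begin{equation}\label{defe}
e(R)=\min_{|P|\leq\delta_0}d_D(E^R,v_P),
\end{equation}
and we denote by $P_R$ a minimum point. Here $\delta_0$ is so small that \eqref{fam} gives $|P_R|\leq Cd_D(E^R,Q)$.

\begin{lemma}\label{glue}
Assume that the degrees in $\J$ lie in $(\beta_-,\beta_+)$, and set $\omega(r)=\max\{r^{\beta_-},r^{\beta_+}\}$. Let $E_j$ be sets and $\eps_j>0$. Assume that for every $m\in\mathbb Z$ there are $P_{j,m}\to0$ with
\[
\limsup_j\eps_j^{-1}d_{2^mD}(E_j,v_{P_{j,m}})\leq\omega(2^m).
\]
Then $\limsup_j\eps_j^{-1}d_{2^mD}(E_j,v_{P_{j,0}})\leq C\omega(2^m)$, with $C$ independent of $m$.
\end{lemma}
\begin{proof}
By \eqref{fam}, $|P_{j,l+1}-P_{j,l}|\leq C\eps_j\omega(2^l)$ on $\{2^l\leq|z|\leq2^{l+1}\}$ for large $j$. By scaling and by the equivalence of norms on $\J$, the component of degree $d$ of this difference is bounded everywhere by $C\eps_j\omega(2^l)(2^{-l}|z|)^d$. We sum over $l$ between $0$ and $m$. Since $\beta_-<d<\beta_+$, we obtain $\|P_{j,m}-P_{j,0}\|_{2^mD}\leq C\eps_j\omega(2^m)$, and we conclude by \eqref{fam}.
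\end{proof}

\begin{proposition}\label{expand}
Let $(v_P)$ be equivariant, with degrees in $[0,\beta)$, and set $\omega(r)=\max\{r^{-1/2},r^\beta\}$. Let $E$ satisfy \eqref{trap} and $d_D(E^R,Q)=o(R^{\beta-2})$. Assume the following.
\begin{enumerate}
\item[(H)] Let $R_j\to\infty$ and $\eps_j\to0$, with $R_j^{5/2}\eps_j\to\infty$, and let $P_j=P_{R_j}$. If
\[
\limsup_j\eps_j^{-1}d_{2^mD}(E^{R_j},v_{P_j})\leq C\omega(2^m)\qquad\text{for every }m\in\mathbb Z,
\]
then $d_D(E^{R_j},v_{P_j}+\eps_jw)=o(\eps_j)$ along a subsequence, for some $w\in\J$.
\end{enumerate}
Then there is a unique $P\in\J$ such that $P^R\to0$ and $d_{RD}(E,v_P)=O(R^{-1/2})$ as $R\to\infty$.
\end{proposition}
\begin{proof}
We consider only large dyadic radii. We claim that $R^2e(R)=O(R^{-1/2})$. Suppose not. Since $R^2e(R)=o(R^\beta)$, the quotient $R^2e(R)/(R^{-1/2}+R^\beta/j)$ attains its maximum at some $R_j$, and this maximum diverges with $j$. Set $\eps_j=e(R_j)$. Then $R_j\to\infty$, $R_j^{5/2}\eps_j\to\infty$, and, for every dyadic $r$ and large $j$,
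\[
d_{rD}\Big(E^{R_j},v_{(P_{rR_j})^{1/r}}\Big)=r^2e(rR_j)\leq\omega(r)\eps_j.
\]
By Lemma \ref{glue}, (H) and \eqref{fam}, we get $d_D(E^{R_j},v_{P_j+\eps_jw})=o(\eps_j)$. This contradicts the definition of $\eps_j$, and proves the claim.

Set $\tilde P_i=(P_{2^i})^{2^{-i}}$, so that $d_{2^iD}(E,v_{\tilde P_i})\leq C2^{-i/2}$. As in Lemma \ref{glue}, the component of degree $d$ of $\tilde P_{i+1}-\tilde P_i$ is bounded by $C2^{-i(d+1/2)}|z|^d$. Since $d\geq0$, $\tilde P_i$ converges to some $P$, and $\|P-\tilde P_i\|_{2^iD}\leq C2^{-i/2}$. The estimate follows from \eqref{fam}, rescaled. In the same way, two admissible choices satisfy $\|P-P'\|_{RD}\to0$, whence $P=P'$.
\end{proof}

\section{The horizontal hyperplane}\label{secplane}

\subsection{Jacobi fields}
In this section $Q=0$ and $r=|z|$. On the unit sphere $\sph$, let $\xi=Jz$, let $\nabla_b$ be the component of the gradient orthogonal to $\xi$, and let $\Delta_b=\Delta_\sph-\xi^2$. If $u=r^2Y$, where $Y$ is a function of $s=\log r$ and of the point of $\sph$, then
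\begin{equation}\label{polar}
r\M u=(\partial_s+2n-1)\frac{2Y+Y_s}{\Lambda}+\divv_\sph\frac{\nabla_\sph Y+\xi}{\Lambda},\qquad \Lambda^2=(2Y+Y_s)^2+|\nabla_\sph Y+\xi|^2.
\end{equation}
In particular, for a function $Y$ on $\sph$,
\begin{equation}\label{sep}
r\Lin(r^\mu Y)=r^{\mu-2}\big(\Delta_b+\mu(\mu+2n-3)\big)Y.
\end{equation}
On the spherical harmonics of bidegree $(k,l)$, $-\Delta_b$ acts as the integer $4kl+(2n-2)(k+l)$ (cf. \cite{Fol}). Therefore the degrees of the homogeneous Jacobi fields on $\rr^{2n}\setminus\{0\}$ form a discrete set, and those in $(-1,2]$ are the following:
\begin{itemize}
\item $0$ and $1$, corresponding to the affine functions;
\item $\gamma$, corresponding to $r^{\gamma-2}\re f$, with $f$ a holomorphic quadratic form;
\item only if $n=2$, the degree $2$, corresponding to $r^{-1}\re g$, with $g$ a holomorphic cubic form.
\end{itemize}
Projecting onto spherical harmonics, we see that a Jacobi field bounded by $C\max\{r^{\beta_-},r^{\beta_+}\}$, where $\beta_-\leq\beta_+$, is a sum of homogeneous ones with degrees in $[\beta_-,\beta_+]$.

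\subsection{Existence}
Set $\mu_k=2+k(\gamma-2)$. The number $\gamma$ is irrational, because $(2n+1)^2-8$ is not a square when $n\geq2$. Moreover, the equation for $\gamma$ gives
\[
\mu_k(\mu_k+2n-3)\in k(1-k)(2n+1)\gamma+\mathbb Z.
\]
Hence, for $k\geq2$, the operator $\Delta_b+\mu_k(\mu_k+2n-3)$ is invertible on the restrictions of polynomials to $\sph$. Every term in the Taylor expansion of \eqref{polar} preserves this class of functions. Fix an integer $L$ with $(L+1)(2-\gamma)\geq3$. Starting from $Y_1=\re f|_\sph$, we can then determine recursively polynomials $Y_k$, homogeneous of degree $k$ in $f$, such that
\begin{equation}\label{formal}
v_f=\sum_{k=1}^Lr^{\mu_k}Y_k\qquad\text{satisfies}\qquad r\M v_f=O\left((|f|r^{\gamma-2})^{L+1}\right)
\end{equation}
where $|f|r^{\gamma-2}$ is small. Increasing $L$ changes $v_f$ by $O(r^{-1})$ at infinity.

\begin{proposition}\label{exist}
Let $u_{f,R}$ be the Lipschitz solution in $B_R$ equal to $v_f$ on $\partial B_R$. There are $A,r_0>0$, depending on $f$, such that, for $R>2r_0$,
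\begin{equation}\label{close}
|u_{f,R}-v_f|\leq Ar^{-1/2}\qquad\text{for }r_0\leq r\leq R.
\end{equation}
As $R\to\infty$, $u_{f,R}$ converges locally uniformly to a continuous function $u_f$. Its subgraph is a minimizer, and $u_f=v_f+O(r^{-1/2})$.
\end{proposition}
\begin{proof}
Set $c_n=\frac12(2n-\frac72)>0$ and $A=\theta r_0^{5/2}$. By \eqref{sep} and \eqref{formal}, for $r\geq r_0$,
\[
r\M\big(v_f\pm Ar^{-1/2}\big)=\mp Ar^{-5/2}\big(c_n+O(r_0^{\gamma-2}+\theta)\big)+O(r^{-3}).
\]
We fix $\theta$ small, and then $r_0$ large. In this way $v_f+Ar^{-1/2}$ is a supersolution, and $v_f-Ar^{-1/2}$ is a subsolution, for $r\geq r_0$.

Let $M$ be the maximum of $u_{f,R}-v_f-Ar^{-1/2}$ on $\partial B_{r_0}$, and suppose $M>0$. By Lemma \ref{comp} in $B_R\setminus\overline B_{r_0}$,
\[
u_{f,R}\leq M+\theta r_0^2/\sqrt2+Cr_0^\gamma\qquad\text{on }\partial B_{2r_0}.
\]
Since constants are solutions, the same bound holds on $\partial B_{r_0}$. Hence $\theta r_0^2(1-1/\sqrt2)\leq Cr_0^\gamma$, which is false for large $r_0$. Thus $M\leq0$, and Lemma \ref{comp} gives the upper bound in \eqref{close}. The lower bound is symmetric. Finally, if $R'>R$, then \eqref{close} and Lemma \ref{comp} give $|u_{f,R'}-u_{f,R}|\leq AR^{-1/2}$ in $B_R$.
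\end{proof}

\subsection{The resonance in $\hh^2$}
Let $n=2$. We endow the holomorphic cubic forms $g$ with the scalar product of $\re g$ in $L^2(\sph)$.

\begin{lemma}\label{cubic}
There are a family $(U_g)$ of smooth functions, modelled on $\{r^{-1}\re g\}$, a homogeneous cubic map $\N$ and a constant $c>0$ such that $\langle\N(g),g\rangle\geq c|g|^4$ and, on compact subsets of $\rr^4\setminus\{0\}$ and for every fixed $\rho>0$,
\[
\M U_g=O(|g|^4),\qquad (U_g)^\rho=U_{g+(\log\rho)\N(g)}+O(|g|^4).
\]
\end{lemma}
\begin{proof}
Let $Y$ be independent of $s$, and set $Y'=\xi Y$ and $G=|\nabla_bY|^2+4Y^2$. Then $\Lambda^2=(1+Y')^2+G$, and \eqref{polar} becomes
\[
\divv_\sph\frac{\nabla_bY}{\Lambda}+\frac{6Y}{\Lambda}+\xi\left(\frac{1+Y'}{\Lambda}\right).
\]
Its terms of order one, two and three are $(\Delta_b+6)Y$ and
\begin{align*}
A_2(Y)&=-Y'(\Delta_b+6)Y-\xi\big(|\nabla_bY|^2+2Y^2\big),\\
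A_3(Y)&=\divv_\sph\big((Y'^2-G/2)\nabla_bY\big)+6(Y'^2-G/2)Y+\xi(GY').
\end{align*}
Write $g=p+iq$ on $\sph$. Then $p'=-3q$, and $\nabla_bp$, $\nabla_bq$ are orthogonal and of equal length. The functions $F=p^2+q^2$ and $N=|\nabla_bp|^2$ are invariant under $\xi$. Thus $A_2(p)=12pq$. Since $Y_2=2pq=\im g^2$ satisfies $\Delta_bY_2=-12Y_2$, we have $(\Delta_b+6)Y_2+A_2(p)=0$.

The remaining term of order three is the polynomial $C_3=A_3(p)+DA_2(p)[Y_2]$. Define $\N(g)$ by requiring that $-5\re\N(g)$ be the projection of $C_3$ onto $\ker(\Delta_b+6)$. Let $Y_3$ be the solution to $(\Delta_b+6)Y_3=-C_3-5\re\N(g)$ orthogonal to this kernel, and set
\[
U_g=r^2\big(p+Y_2+Y_3+s\re\N(g)\big).
\]
The linear part of \eqref{polar} is $\partial_s^2+5\partial_s+6+\Delta_b$. Hence $\M U_g=O(|g|^4)$, and the scaling property is clear.

It remains to estimate $5\langle\N(g),g\rangle=-\int_\sph pC_3$. Integrating by parts,
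\begin{align*}
\int pA_3(p)&=\int\left(\tfrac12N^2-18q^2N-p^2N+18p^2q^2-12p^4\right),\\
\int p\,DA_2(p)[Y_2]&=\int\left(-60p^2q^2-12q^2N\right).
\end{align*}
The averages of $p^2$, $q^2$, $p^4$ and $p^2q^2$ on the orbits of $\xi$ are $F/2$, $F/2$, $3F^2/8$ and $F^2/8$. Therefore
\[
\int pC_3=\int\left(\tfrac12N^2-\tfrac{31}2FN-\tfrac{39}4F^2\right).
\]
As $|\nabla_b\re g^2|^2=4FN$, the eigenvalue equation for $\re g^2$ gives $\int FN=\frac32\int F^2$. Moreover $N=3F+\frac14\Delta_bF$, and $F$ is a sum of harmonics of bidegree $(l,l)$ with $l\leq3$. On these, $3+\frac14\Delta_b$ has eigenvalues $\lambda\in[-9,3]$, so that $\lambda^2\leq27-6\lambda$. Hence
\[
\int N^2\leq27\int F^2-6\int FN=18\int F^2.
\]
We conclude that $\int pC_3\leq-24\int F^2$.
\end{proof}

\subsection{Rate of convergence and classification}
We return to arbitrary $n\geq2$.

\begin{proposition}\label{rate}
If a minimizer $E$ is asymptotic to $\{t<0\}$, then $d_D(E^R,0)=O(R^{-\eta})$ for some $\eta>0$.
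\end{proposition}
\begin{proof}
If $n=2$ we use the family $(U_g)$. If $n\geq3$ we use the trivial family, so that $g=0$ and $U_0=0$. Fix $\eta$ so small that $[2-4\eta,2+4\eta]$ contains no degree of a Jacobi field other than, possibly, $2$. For $i\geq i_0$, let $e_i$ be the minimum \eqref{defe} at $R=2^i$, attained at $g_i$. Set
\[
b_i=\max\{|g_i|,e_i^{2/7}\}.
\]
By \eqref{trap}, $b_i\to0$. Since $d_D(E^{2^i},0)\leq Cb_i$, it suffices to show that $2^{\eta i}b_i$ is bounded.

Suppose not, and set $\bar b_i=\max_{l\geq i}b_l$. Choose an index at which $2^{\eta i}\bar b_i$ exceeds all its previous values, and increase it until $b_i=\bar b_i$. In this way we find infinitely many $i$ such that $b_i>0$ and
\begin{equation}\label{pick}
b_{i+m}\leq b_i\max\{1,2^{-\eta m}\}\qquad\text{for every }m\geq i_0-i.
\end{equation}
We argue along these indices, with $\eps_i=b_i^{7/2}$. For fixed $m$, \eqref{pick} gives
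\[
d_{2^mD}\big(E^{2^i},(U_{g_{i+m}})^{2^{-m}}\big)=4^me_{i+m}\leq4^m\max\{1,2^{-4\eta m}\}\eps_i.
\]
By Lemma \ref{cubic}, $(U_{g_{i+m}})^{2^{-m}}$ differs from a member of the family by $O(b_i^4)=o(\eps_i)$, and $\M U_{g_i}=o(\eps_i)$. We can therefore apply Lemma \ref{glue}, with $\beta_\pm=2\pm4\eta$, and then Proposition \ref{compact} in $\rr^{2n}\setminus\{0\}$. The limit Jacobi field is bounded by $C\max\{r^{2-4\eta},r^{2+4\eta}\}$, hence it is homogeneous of degree two. By \eqref{fam} and the definition of $e_i$, we infer that $e_i=o(\eps_i)$ along a subsequence. Thus $b_i=|g_i|$ for large $i$ in this subsequence.

If $n\geq3$, this is a contradiction. If $n=2$, the functions $U_{g_i}$ and $(U_{g_{i+1}})^{1/2}$ differ by $O(\eps_i)$ on $D\cap2D$. By Lemma \ref{cubic} and \eqref{fam},
\[
g_{i+1}=g_i+(\log2)\,\N(g_i)+O\big(|g_i|^{7/2}\big).
\]
Hence $|g_{i+1}|^2\geq|g_i|^2+c|g_i|^4-C|g_i|^{9/2}>b_i^2$, which contradicts \eqref{pick}.
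\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Existence follows from Proposition \ref{exist}, and the left translates of $\{t<u_f\}$ are clearly asymptotic to $\{t<0\}$. Conversely, let $E$ be a minimizer asymptotic to $\{t<0\}$, and let $\eta$ be as in Proposition \ref{rate}. Choose $\max\{\gamma,2-\eta\}<\beta<2$, and increase $L$ so that $L\eta\geq3$. Set
\[
P=c+\langle Jh,z\rangle+r^{\gamma-2}\re f,\qquad v_P=c+\tau_hv_f.
\]
This is an equivariant family, smooth in $P$ and modelled on the space $\J$ of the Jacobi fields of degrees $0$, $1$ and $\gamma$.

We check (H). As $|P_j|\leq CR_j^{-\eta}$, \eqref{formal} gives $\M v_{P_j}=O(R_j^{-3})=o(\eps_j)$ locally uniformly in $\rr^{2n}\setminus\{0\}$. Proposition \ref{compact} then provides a Jacobi field bounded by $C\max\{r^{-1/2},r^\beta\}$, which must belong to $\J$.

By Proposition \ref{expand}, $d_{RD}(E,c+\tau_hv_f)=O(R^{-1/2})$ for a unique triple $(f,h,c)$. After a left translation, $h=0$ and $c=0$. By \eqref{close}, $d_{RD}(E,u_{f,4R})=O(R^{-1/2})$, and Lemma \ref{comp} extends this bound to $\overline B_R$. Letting $R\to\infty$, we conclude that $E=\{t<u_f\}$.
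\end{proof}

\section{The hyperbolic paraboloid}\label{secparab}

In this section $Q=\langle x,y\rangle$, $r=|x|$ and $\Sigma=\{x=0\}$. If $\phi$ depends only on $x$, then $W_{Q+\phi}=(\nabla\phi,2x)$, and $\M(Q+\phi)=0$ is equation \eqref{reduced}. We set $I_a(x)=r^{\sigma-1}\langle a,x\rangle$.

\subsection{The invariant solutions}
Our classification needs solutions to \eqref{reduced} with precise asymptotics. We obtain them through the approximation scheme of \cite{GV}.

\begin{proposition}\label{inv}
There is a locally Lipschitz weak solution $\phi$ to \eqref{reduced} in $\rr^n$, smooth away from the origin, odd in $x_1$ and invariant under the orthogonal maps fixing $e_1$, such that, for large $r$,
\begin{equation}\label{asym}
|\phi-I_{e_1}|\leq C|x_1|r^{-1/10},\qquad|\nabla^k\phi|\leq C_kr^{\sigma-k}\quad(k\geq0).
\end{equation}
\end{proposition}
\begin{proof}
For $\kappa\in(0,1]$ and large $R$, consider the problem
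\begin{equation}\label{regul}
\mathcal Q\phi:=\big(|\nabla\phi|^2+4r^2+\kappa^2\big)\Delta\phi-\nabla^2\phi(\nabla\phi,\nabla\phi)-4\langle x,\nabla\phi\rangle=0\ \text{ in }B_R,\qquad\phi=Kx_1\ \text{ on }\partial B_R.
\end{equation}
If $\phi$ is a solution, then $u=Q+\phi$ solves $\divv\big(W_u/\sqrt{\kappa^2+|W_u|^2}\big)=0$. This equation is invariant under left translations and under the rotations $z\mapsto e^{i\theta}z$. Hence $\langle\nabla u,Jz\rangle$ and the components of $\nabla u-Jz$ solve its linearization, and
\[
|W_u|^2=|\nabla u-Jz|^2+4\langle\nabla u,Jz\rangle
\]
is a subsolution. Therefore $|\nabla\phi|^2+4r^2$ satisfies the maximum principle. Moreover, the functions $Kx_1\pm\frac12(R^2-r^2)$ are barriers for \eqref{regul}, so that $|\nabla\phi|\leq K+R$ on $\partial B_R$. By the method of continuity in $K$ (cf. \cite{GT}), \eqref{regul} has a unique smooth solution, which has the stated symmetries. We choose $K=R^{\sigma-1}$.

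\textbf{Height estimate.} We work in $\{x_1>0\}$, where $\phi\geq0$. Set $\theta=9/10$. As $\sigma\leq(1+\sqrt5)/2$, we have $3\sigma-4<\theta<1$. Notice that
\[
(r^2\Delta-r\partial_r)(x_1r^{\mu-1})=\big(\mu(\mu+n-3)-(n-1)\big)x_1r^{\mu-1}.
\]
The coefficient vanishes for $\mu=\sigma$ and is negative for $\mu=\theta$. For $r\geq r_0$, consider
\[
\phi^+=x_1\Big(r^{\sigma-1}+\tfrac{\sigma-1}{1-\theta}\,r_0^{\sigma-\theta}r^{\theta-1}\Big),\qquad\phi^-=x_1\big(r^{\sigma-1}-r_0^{\sigma-\theta}r^{\theta-1}\big).
\]
The terms of $\mathcal Q\phi^\pm$ which are cubic in $\phi^\pm$, or contain $\kappa$, are odd in $x_1$ and of size $O(x_1r^{3\sigma-5})$, uniformly in $r_0$. Hence $\pm\mathcal Q\phi^\pm\leq0$ if $r_0$ is large. At $r=r_0$, $\phi^-$ vanishes and $\phi^+/x_1$ has zero derivative. We can thus extend $\phi^+$ to $B_{r_0}$ as a $C^1$ function by a multiple of $x_1$, which is a supersolution. By comparison, $\phi^-\leq\phi\leq\phi^+$ for $r_0\leq r\leq R$, and $0\leq\phi\leq\phi^+$ in $B_{r_0}$.

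\textbf{Gradient estimate.} Assume that $|W_u|\leq4\rho$ for $r\leq\rho$, as is the case for $\rho=R$. Then $\phi^\rho$ solves a uniformly elliptic equation in $\{1/4<r<1\}$, and $|\phi^\rho|\leq C\rho^{\sigma-2}$. By interior estimates, all its derivatives are $O(\rho^{\sigma-2})$ on $\{1/3\leq r\leq3/4\}$. If $\rho$ exceeds a fixed constant, it follows that $|W_u|\leq2\rho$ for $r=\rho/2$, and then for $r\leq\rho/2$ by the maximum principle. Iterating, we obtain the second bound in \eqref{asym} for $r\leq R/2$, together with local Lipschitz bounds independent of $R$ and $\kappa$. We conclude by letting $\kappa\to0$ and $R\to\infty$.
\end{proof}

For $a\neq0$, let $\ell=|a|^{1/(2-\sigma)}$, choose $O\in O(n)$ with $Oe_1=a/|a|$, and set
\[
\phi_a(x)=\ell^2\phi(O^{-1}x/\ell).
\]
Then $(\phi_a)^R=\phi_{R^{\sigma-2}a}$, and $Q+\phi_a$ is an entire Lipschitz solution. By \eqref{asym} and interpolation, $\psi=\phi-I_{e_1}$ satisfies $|\psi|+r|\nabla\psi|\leq C(1+r)^{\sigma'}$ for some $\sigma'\in(0,\sigma)$. Hence $|\partial_a(\phi_a-I_a)|\leq C\ell^{\sigma-\sigma'}$ on bounded sets, for small $a$. Thus, uniformly on bounded sets,
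\begin{equation}\label{dep}
\phi_a-\phi_{a'}=I_{a-a'}+o(|a-a'|),\qquad\nabla\phi_a\to0\qquad\text{as }a,a'\to0.
\end{equation}
Let $\J$ be the space of the functions
\[
P=c+2\langle b,y\rangle+I_a(x)+\langle Ay,y\rangle-\langle Ax,x\rangle,
\]
where $c\in\rr$, $a,b\in\rr^n$ and $A$ is a real symmetric matrix. Set
\begin{equation}\label{famp}
v_P=c+\tau_{(b,0)}\big[(Q+\phi_a)\circ e^{-iA}\big].
\end{equation}
Every $v_P$ is an entire Lipschitz solution, and the family is equivariant. By \eqref{dep}, it satisfies \eqref{fam} for \emph{every} compact $K\subseteq\rr^{2n}$. Moreover $v_P\to Q$ smoothly away from $\Sigma$ as $P\to0$.

\subsection{Jacobi fields}
Here $W_Q=(0,2x)$, and
\[
2\Lin w=\divv_x\frac{\nabla_xw}{r}+\frac1r\Big(\Delta_yw-\nabla^2_yw\big(\tfrac xr,\tfrac xr\big)\Big).
\]
We call $w$ an \emph{entire Jacobi field} if it is locally bounded on $\rr^{2n}$, if $|\Pi\nabla w|^2/r\in L^1_{loc}(\rr^{2n})$, and if $\Lin w=0$ weakly in the whole $\rr^{2n}$. The elements of $\J$ are entire Jacobi fields. The weight $1/r$ is a Muckenhoupt $A_2$ weight, since $n\geq2$. Hence smooth functions are dense in the corresponding Sobolev space.

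If an entire Jacobi field is independent of $y$, its component along a spherical harmonic of degree $l$ is a multiple of $r^{\sigma_l}$, where $\sigma_l(\sigma_l+n-3)=l(l+n-2)$ and
\begin{equation}\label{sigmas}
\sigma_0=0,\qquad\sigma_1=\sigma\in(1,2),\qquad2<\sigma_2<\sigma_3<\cdots.
\end{equation}
Indeed, the second solution of the radial equation is unbounded if $l\geq1$, and has non-zero flux through $\Sigma$ if $l=0$. We fix $\beta$ with $2<\beta<\min\{1+\sigma,\sigma_2\}$.

\begin{lemma}\label{liou}
An entire Jacobi field with $|w|\leq C(1+|z|)^\beta$ belongs to $\J$.
\end{lemma}
\begin{proof}
Let $\tilde w$ be a mollification of $w$ in the variable $y$, and let $g$ be a third order $y$-derivative of $\tilde w$. Then $g$ is an entire Jacobi field with polynomial growth, whose full gradient is locally in $L^2(dz/r)$. The operator $\Lin$ is hypoelliptic away from $\Sigma$, and it is invariant under dilations and $y$-translations. By interior estimates, for $\rho\geq1$,
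\[
|g(\rho z)|\leq C\rho^{\beta-3}(1+|y|)^\beta\qquad\text{if }|x|=1.
\]
For small $\lambda>0$, the function $\Psi=(2-r^2)\exp\big(\lambda\sqrt{1+|y|^2}\big)$ is a weak supersolution in $\{r<1\}$, because $r\divv_x(r^{-1}\nabla_xr^2)=2n-2>0$. Moreover, $\Psi$ dominates $g(\rho\,\cdot)$ as $|y|\to\infty$. Testing the equation with $(\pm g(\rho\,\cdot)-C\rho^{\beta-3}\Psi)_+$, we get $|g(\rho z)|\leq C\rho^{\beta-3}\Psi(z)$ for $r<1$. As $\beta<3$, letting $\rho\to\infty$ gives $g=0$.

Therefore $w$ is a polynomial in $y$ of degree at most two, and its coefficients of order $k$ are $O((1+r)^{\beta-k})$. The leading coefficients are entire Jacobi fields independent of $y$. By \eqref{sigmas}, those of order two are constant, and we remove them by subtracting $\langle Ay,y\rangle-\langle Ax,x\rangle$. Those of order one are then constant, since $\beta-1<\sigma$, and we remove them as well. What remains is of the form $c+I_a$, since $\beta<\sigma_2$.
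\end{proof}

\subsection{Classification}

\begin{proposition}\label{class}
A minimizer $E$ asymptotic to $\{t<Q\}$ is the subgraph of $c+\tau_{(b,0)}(Q+\phi_a)$ for some $a$, $b$ and $c$.
\end{proposition}
\begin{proof}
We check (H) for the family \eqref{famp}. Write $E_j=E^{R_j}$ and $v_j=v_{P_j}$. As $v_j$ is an exact solution, Lemma \ref{comp} extends the assumed bound from $D$ to the unit ball. Hence $d_K(E_j,v_j)=O(\eps_j)$ for every compact $K\subseteq\rr^{2n}$. Proposition \ref{compact} gives a Jacobi field $w$ in $\rr^{2n}\setminus\Sigma$, with $|w|\leq C(1+|z|)^\beta$.

We claim that $w$ is an entire Jacobi field. By \eqref{famp}, $|W_j|\geq2\operatorname{dist}(z,\Sigma_j)$, where $\Sigma_j\to\Sigma$ are affine subspaces of codimension $n\geq2$. Thus the functions $1/|W_j|$ are locally equi-integrable. The field $\nu_j$ is smooth and divergence-free away from $\Sigma_j$, and we set $\nu_j=0$ on $\Sigma_j$. Cutting off near $\Sigma_j$, we see that \eqref{cut2} holds, without its last term, for every ball $B\subseteq\rr^{2n}$. Its right-hand side passes to the limit by equi-integrability, while on the left we only need the lower bound away from $\Sigma$. So \eqref{limmin} holds for every ball, and in particular $w$ has locally finite energy. We can approximate $w$ in energy by bounded smooth functions, mollifying first in $y$ and then in all variables. The argument following \eqref{limmin} then proves the claim. By Lemma \ref{liou}, $w\in\J$.

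It remains to prove uniform convergence near $\Sigma$. Replacing $P_j$ with $P_j+\eps_jw$, we may assume by \eqref{fam} that $w=0$. Let $M$ be such that $d_{\overline B_5}(E_j,v_j)\leq M\eps_j$. Fix $\delta\in(0,1)$. For $|y_0|\leq2$, set
\[
T=\{r<\delta,\ |y-y_0|<1\},\qquad P'=(M+1)\big(|y-y_0|^2-r^2+\delta^2\big)+\delta^2\in\J.
\]
On $\partial T$, we have $P'\geq\delta^2$ where $r=\delta$, and $P'\geq M+1$ where $|y-y_0|=1$. Moreover, by \eqref{fam},
\[
v_{P_j+\eps_jP'}=v_j+\eps_jP'+o(\eps_j)\qquad\text{on }\overline B_5.
\]
Hence, for large $j$, $E_j$ lies below this solution over a neighborhood of $\partial T$. By Lemma \ref{comp}, the same holds over $T$. At the points $(x,y_0)$ with $r\leq\delta$, the height of $E_j$ above $v_j$ is therefore at most $((M+2)\delta^2+o(1))\eps_j$, uniformly in $y_0$. The lower bound is symmetric. Since $\delta$ is arbitrary, $d_D(E_j,v_j)=o(\eps_j)$, and (H) holds.

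As $\beta>2$, Proposition \ref{expand} applies. It gives $P$ such that $d_{RD}(E,v_P)\to0$ and $P^R\to0$. The first property and Lemma \ref{comp} imply that $E=\{t<v_P\}$. The second one implies that $A=0$.
\end{proof}

\subsection{Identification of the counterexample}

\begin{proposition}\label{ident}
Let $u\in C^\infty(\rr^n)$ be a solution to \eqref{reduced}, odd and strictly increasing in $x_1$. Then $u=\phi_a$ for some $a\neq0$.
\end{proposition}
\begin{proof}
It suffices to show that $u=o(r^2)$. Indeed, Proposition \ref{class} then gives $u(x)=c+2\langle b,y\rangle+\phi_a(x+b)$, whence $b=0$, $c=0$ and $a\neq0$.

Suppose that $u_j=u^{R_j}$ satisfies $\sup_{B_1}u_j\geq c>0$ for some $R_j\to\infty$. By monotonicity, $u_j\geq c$ at some point of $\{x_1=1,\ r\leq2\}$. Let $H=\{x\in\rr^n:x_1>0\}$. In $H\times\rr$, the subgraphs of the functions $u_j\geq0$ are area-minimizing for the smooth Riemannian metric
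\[
(2r)^{2/n}\big(dx^2+dt^2/(4r^2)\big).
\]
A subsequence converges to an area-minimizing subgraph which contains $\{t<0\}$ and, by the density estimates, differs from it. By the strict maximum principle (cf. \cite{Sim2}), its boundary does not meet $\{t=0\}$. Hence the $u_j$ are bounded away from zero on compact subsets of $H$, for large $j$. Away from the origin, small multiples of Hopf's barrier are subsolutions to \eqref{reduced}. Therefore $u_j\geq c'x_1$ on $H\cap\partial B_1$, that is, $u\geq c'R_jx_1$ on $H\cap\partial B_{R_j}$, with $c'>0$.

By \eqref{asym} and comparison in large half-balls, $\phi_{se_1}\leq u$ in $H$ for every $s>0$, and $\phi_{se_1}$ is non-decreasing in $s$. Thus $U=\lim_{s\to\infty}\phi_{se_1}$ is locally bounded in $H$ and homogeneous of degree two. By interior gradient estimates (cf. \cite{Sim1}), it is a smooth solution to \eqref{reduced} in $H$. Using \eqref{asym} with small $s$, we have $U\geq c''x_1r$ for some $c''>0$. Hence $U/x_1^2$ attains a positive minimum $m$ in $H$. On the other hand, for $\kappa=0$,
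\[
\mathcal Q(mx_1^2)=8m(r^2-x_1^2)\geq0.
\]
By the strong maximum principle $U=mx_1^2$, which contradicts $U\geq c''x_1r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parab}]
The functions $\phi_a$ are given by Proposition \ref{inv}. The subgraphs of $Q+\phi_a$, and their left translates, are minimizers asymptotic to $\{t<Q\}$. The converse is Proposition \ref{class}. By Proposition \ref{ident}, the solution of \cite[Theorem 1.2]{GV} equals $\phi_{a_0}$ for some $a_0\neq0$. Every $\phi_a$ with $a\neq0$ is obtained from $\phi_{a_0}$ by a dilation and by an element of $O(n)\subseteq U(n)$. In particular it is smooth, and the proof is complete.
\end{proof}

\end{document}
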